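\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ei}{E_{\rm ind}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{The stability threshold of relativistic matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
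We determine, up to absolute constants, the region of parameters in which relativistic Coulomb matter with $q$ spin states is stable, and we find the exact asymptotics of its boundary at weak coupling. In particular, the critical fine structure constant is asymptotic to a multiple of $q^{-1/4}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $q,N\in\NN$ and $\alpha,Z>0$. For a finite set $R=\{R_1,\dots,R_M\}\subset\R^3$ we study the operator
\begin{equation}\label{def:H}
H=\sum_{j=1}^N|p_j|+\alpha\Big(\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{j,k}\frac{Z}{|x_j-R_k|}+\sum_{k<l}\frac{Z^2}{|R_k-R_l|}\Big),
\end{equation}
where $|p|=(-\Delta)^{1/2}$. It is understood as a quadratic form on the functions of finite kinetic energy in $\bigwedge^N L^2(\R^3;\mathbb C^q)$. It describes $N$ electrons with $q$ spin states and $M$ nuclei of charge $Z$, and $\alpha$ is the fine structure constant.

We call the triple $(q,\alpha,Z)$ \emph{stable} if $H\ge0$ for all $N$ and $R$, and \emph{unstable} otherwise. This notion also governs the massive case. Indeed, replace $|p|$ by $\sqrt{-\Delta+m^2}-m$. For a stable triple the energy is then at least $-mN$. For an unstable one, a dilation of the electrons and the nuclei sends it to $-\infty$ with $N$ and $M$ fixed.

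The Coulomb potential is critical for $|p|$. For one electron and one nucleus the threshold is $Z\alpha=2/\pi$. Jakubowski, Kaleta and Szczypkowski \cite{JKS} obtained sharp heat kernel estimates for the massive one-centre operator up to this threshold, and proved blowup beyond it. The physical interest in that operator comes from the question where the threshold lies for \eqref{def:H}. Lieb and Yau \cite{LY} showed that the condition $Z\alpha\le2/\pi$ is not sufficient, because many subcritical nuclei can collapse together. Our aim is to find the missing condition.

\subsection{Main results}

The first theorem covers all values of the parameters.

\begin{theorem}\label{thm:all}
There are absolute constants $0<c<C<\infty$ such that $(q,\alpha,Z)$ is
\begin{align*}
&\text{stable if}&& Z\alpha\le 2/\pi\quad\text{and}\quad q\alpha^3(Z^2+\alpha)\le c,\\
&\text{unstable if}&& Z\alpha> 2/\pi\quad\text{or}\quad q\alpha^3(Z^2+\alpha)\ge C.
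\end{align*}
\end{theorem}

The exact position of the boundary involves three constants. We write
$$
I(\rho)=\int_{\R^3}\rho^{4/3},\qquad D(\sigma)=\frac12\iint\frac{\sigma(\d x)\sigma(\d y)}{|x-y|}.
$$
Let $K$ be the best constant in the inequality of Daubechies \cite{Dau},
\begin{equation}\label{def:K}
\Tr |p|\gamma\ge K I(\rho_\gamma),
\end{equation}
where $0\le\gamma\le1$ is a trace class operator on $L^2(\R^3)$ with density $\rho_\gamma$. One has $0.826\,K_{\rm cl}\le K\le K_{\rm cl}=\frac34(6\pi^2)^{1/3}$, see \cite{FHJN}.

The energy of unit point charges in a background $\rho$ is
$$
J(\rho,R)=\sum_{k<l}\frac1{|R_k-R_l|}-\sum_k\int\frac{\rho(x)\,\d x}{|x-R_k|}+D(\rho).
$$
Let $E_n$ be the minimum of $J(\one_B,R)$ over $n$-point subsets $R$ of a closed ball $B$ of volume $n$. By Lieb and Narnhofer \cite{LN}, the jellium constant
\begin{equation}\label{def:cJ}
c_J=-\lim_{n\to\infty}E_n/n
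\end{equation}
exists. It satisfies $1.4442\le c_J\le1.4508$, see also \cite{LeLS}. Finally, let
$$
\omega(g)=\tfrac12\big(1+g-\sqrt{1+2g}\,\big),\qquad g\ge0,
$$
and
\begin{equation}\label{def:cF}
c_F=\int_{\R^3}|\xi|\,\omega\Big(\frac{4\pi}{|\xi|^3}\Big)\frac{\d\xi}{(2\pi)^3}
=\Big(\frac2{\pi^2}\Big)^{1/3}\frac{\Gamma(2/3)\Gamma(5/3)}{\Gamma(7/3)}=0.603\ldots
\end{equation}
Here is our main result.

\begin{theorem}\label{thm:MAIN}
Let $\Lambda=c_J\,\alpha Z^{2/3}+c_F\,\alpha^{4/3}$. For every $\eps\in(0,1)$ there is $\alpha_0>0$ such that for all $q\in\NN$, $0<\alpha\le\alpha_0$ and $0<Z\le\alpha_0/\alpha$, the triple $(q,\alpha,Z)$ is
$$
\text{stable if}\quad q^{1/3}\Lambda\le(1-\eps)K,\qquad
\text{unstable if}\quad q^{1/3}\Lambda\ge(1+\eps)K.
$$
\end{theorem}

Let $\alpha_c(q,Z)$ be the supremum of those $\alpha$ for which $(q,\alpha,Z)$ is stable. Above the \emph{critical fine structure constant} $\alpha_c(q)=\sup_{Z>0}\alpha_c(q,Z)$, matter collapses however small the nuclear charge is.

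\begin{corollary}\label{cor:crit}
For every $Z>0$,
$$
\lim_{q\to\infty}q^{1/3}Z^{2/3}\alpha_c(q,Z)=\frac{K}{c_J},\qquad\text{and}\qquad
\lim_{q\to\infty}q^{1/4}\alpha_c(q)=\Big(\frac K{c_F}\Big)^{3/4}.
$$
\end{corollary}

\noindent
The first limit lies between $1.66$ and $2.03$, and the second between $2.8$ and $3.3$.

\begin{remark}
The boundary in Theorem~\ref{thm:MAIN} lies at large $q$. We do not improve the known numerical conditions for $q=2$. When $Z\alpha$ is of order one and $\alpha$ is small, the boundary is described by a one-body variational problem, which we do not solve explicitly, see Subsection~\ref{sec:heavy}. Theorem~\ref{thm:MAIN} also has a version that gives the largest stable number of bosons, see Subsection~\ref{sec:bosons}.
\end{remark}

\subsection{Methods}

We split the Coulomb energy of a state with density $\rho$ into the energy of the nuclei in the background $\rho$ and the indirect energy of the electrons. The first part produces $c_J$ and the second produces $c_F$. Since $H$ is homogeneous and $N$ is arbitrary, $\rho$ may have structure on any number of length scales. All our lower bounds are therefore scale invariant. The steps towards stability are:
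\begin{enumerate}
\item[$(L_1)$] a bound for $J(\rho,R)$ with the constant $c_J$ (Proposition~\ref{prop:J}),
\item[$(L_2)$] an operator inequality for one density fluctuation in one ball (Lemma~\ref{lem:mode}),
\item[$(L_3)$] a version of \eqref{def:K} that uses only the highly occupied modes (Lemma~\ref{lem:low}).
\end{enumerate}
Step $(L_2)$ follows from one commutator, and it gives the Bogoliubov energy of the mode with the right constant. After integration over all balls it replaces the Lieb--Oxford inequality, and the loss $\alpha I(\rho)$ becomes $\alpha^{4/3}I(\rho)$. It does, however, use up the kinetic energy of each mode to which it is applied. Step $(L_3)$ shows that the remaining modes still yield the constant $K$.

The steps towards instability are:
\begin{enumerate}
\item[$(U_1)$] a random arrangement of nuclei adapted to a given density (Lemma~\ref{lem:nuclei}),
\item[$(U_2)$] a correlated state of the electrons (Proposition~\ref{prop:trial}).
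\end{enumerate}
In $(U_2)$ the electrons that share a spin state are treated as one composite boson. These bosons condense into a Slater determinant that is nearly optimal in \eqref{def:K}.

\subsection{Historical and bibliographical comments}

The value $2/\pi$ goes back to Kato and Herbst \cite{Her}. Stability of \eqref{def:H} was first proved for $N=1$ by Daubechies and Lieb \cite{DL}, and for all $N$ in restricted ranges of parameters by Conlon \cite{Con} and by Fefferman and de la Llave \cite{FL}. Lieb and Yau \cite[Theorems~2 and~3]{LY} proved that $(q,\alpha,Z)$ is
\begin{equation}\label{LY}
\text{stable if } Z\alpha\le\tfrac2\pi \text{ and } q\alpha\le\tfrac1{47},\qquad
\text{unstable if } \alpha>\tfrac{128}{15\pi}.
\end{equation}
They also showed instability for $\alpha q^{1/3}Z^{2/3}>36$. Lieb, Loss and Siedentop \cite{LLS} proved stability when
$$
\tfrac\pi2Z+2.2159\,q^{1/3}Z^{2/3}+1.0307\,q^{1/3}\le1/\alpha .
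$$
These results leave a factor of about $80$ or more in the first limit of Corollary~\ref{cor:crit}. For $\alpha_c(q)$ they give only $0.97\,q^{-1/3}\le\alpha_c(q)\le2.72$. See \cite{LS} for the general theory, \cite{FLS} for magnetic fields, and the recent paper \cite{RSS} for non-abelian fields, where the coupling is again assumed to be $O(q^{-1/3})$.

The mechanism behind the first term of $\Lambda$, a lattice of nuclei inside a smooth cloud, appears in Lieb \cite{Lie}. Proposition~\ref{prop:J} has the form of the bound of Benguria, Bley and Loss \cite{BBL} for the indirect energy. Its proof uses the electric field of smeared charges as in Rougerie and Serfaty \cite{RS}, with nearest neighbour radii as in \cite{LeS}.

The second term of $\Lambda$ is a relativistic counterpart of Foldy's law \cite{Fol}. For non-relativistic bosons the order of this law was established by Conlon, Lieb and Yau \cite{CLY}, the sharp lower bound by Lieb and Solovej \cite{LSo}, and the sharp upper bound by Solovej \cite{Sol}, whose trial state we adapt. Bounding density fluctuations by an uncertainty relation is an idea of Pitaevskii and Stringari \cite{PS}. Decompositions of the kinetic and Coulomb energies over balls come from \cite{FL}, and in $(L_3)$ we use the splitting argument of Hedberg \cite{Hed}.

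\subsection{Notation and organization}

We put $a\wedge b=\min\{a,b\}$. The Fourier transform is unitary. The letter $C$ stands for positive constants that may change from line to line. A \emph{density} is a function $\rho\ge0$ with $\sqrt\rho\in H^{1/2}(\R^3)$. Expectations in a quantum state are denoted by $\langle\cdot\rangle$, and averages over random sets by $\EE$.

Section~\ref{sec:prel} collects the tools. Section~\ref{sec:nuc} deals with the nuclei. Section~\ref{sec:el} deals with the electrons and ends with the proof of Theorem~\ref{thm:MAIN}. The other results are derived in Section~\ref{sec:further}.

\section{Preliminaries}\label{sec:prel}

\subsection{The kinetic energy}

Let
$$
\E(u)=\langle u,|p|u\rangle=\frac1{2\pi^2}\iint\frac{|u(x)-u(y)|^2}{|x-y|^4}\,\d x\d y,
$$
and let $\E_B(u)$ be the same integral taken over $B\times B$. Kato's inequality states that $|x-z|^{-1}\le\frac\pi2|p|$, and the constant is sharp \cite{Her}. If $B$ is a ball with centre $z$ and $\bar u$ is the mean of $u$ on $B$, then
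\begin{equation}\label{local}
\int_B\frac{|u-\bar u|^2}{|x-z|}\,\d x+\|u-\bar u\|_{L^3(B)}^2\le C\E_B(u).
\end{equation}
Indeed, by scaling we may take the unit ball, where $\|u-\bar u\|_{L^2(B)}^2\le C\E_B(u)$. We then extend $u-\bar u$ to $H^{1/2}(\R^3)$ by \cite[Theorem~5.4]{DPV} and apply the inequalities of Kato and Sobolev.

For a trace class operator $\gamma\ge0$, the triangle inequality in $\ell^2$ and \eqref{def:K} give
\begin{equation}\label{kin}
\Tr|p|\gamma\ge\E(\sqrt{\rho_\gamma}),\qquad \Tr|p|\gamma\ge K\|\gamma\|^{-1/3}I(\rho_\gamma).
\end{equation}

\subsection{The Coulomb energy}

Let $\Psi$ be a normalized state of finite kinetic energy. Its one-body density matrix $\gamma$, summed over spin, satisfies $0\le\gamma\le q$. We put
$$
\rho=\rho_\gamma,\qquad T=\Tr|p|\gamma,\qquad \Ei=\Big\langle\sum_{i<j}|x_i-x_j|^{-1}\Big\rangle-D(\rho).
$$
All Coulomb integrals are finite by Kato's inequality, and
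\begin{equation}\label{split}
\langle H\rangle=T+\alpha\Ei+\alpha Z^2J(\rho/Z,R).
\end{equation}
We recall that $D(\sigma)=2\pi\int|\hat\sigma(\xi)|^2|\xi|^{-2}\d\xi$. Thus $D^{1/2}$ is a norm, and $D(\dv F)\le2\pi\|F\|_2^2$ for vector fields $F$. Moreover, $D(\sigma)\le C\|\sigma\|_{6/5}^2$.

Let $R'$ be a Poisson random set with an integrable intensity $\varpi\ge0$ of finite energy. Its second factorial moment measure is $\varpi\otimes\varpi$. Therefore
\begin{equation}\label{Poisson}
\EE J(\sigma+\varpi,R\cup R')=J(\sigma,R),
\end{equation}
provided the potentials of $|\sigma|$ and $\varpi$ are bounded. The integrable background $\sigma$ may change sign here.

\subsection{Decomposition over balls}\label{sec:balls}

Let $\psi$ be the Laplacian of a smooth real radial function supported in the unit ball, with $\|\psi\|_2=1$. The moments $m_j=\int|\xi|^j|\hat\psi(\xi)|^2\d\xi$ are finite for $j\ge-5$.

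\begin{lemma}\label{lem:psi}
For every $\delta>0$ one can choose $\psi$ so that
$$
m_{-3}m_{-5}\le(1+\delta)m_{-4}^2\qquad\text{and}\qquad m_{-4}\le(1+\delta)m_{-1}^4.
$$
\end{lemma}
\begin{proof}
Fix a real $\chi\in C_c^\infty(0,1)$, $\chi\ne0$. Let $\psi$ be the normalized multiple of $\Delta\big(\chi(|x|)|x|^{-1}\sin k|x|\big)$. The distribution of $s=|\xi|$ under $|\hat\psi|^2\d\xi$ is proportional to $s^4h_k(s)^2\d s$, where
$$
h_k(s)=\int_0^1\chi(r)\sin(kr)\sin(sr)\,\d r.
$$
We have $|h_k(s)|\le C_n(1\wedge s)(1+|s-k|)^{-n}$ for every $n$, and $\int_0^\infty h_k^2$ has a positive limit as $k\to\infty$. Hence $k^{-j}m_j\to1$ for $j\ge-5$, and we take $k$ large.
\end{proof}

To each ball $B=B(z,r)$ we attach the functions
$$
e_B(x)=r^{-3/2}\psi\big((x-z)/r\big),\qquad f_B=|B|^{1/2}e_B.
$$
The norm $\|f_B\|_\infty$ does not depend on $B$. On the set of balls we use the measure $\d\mu=(2\pi^2m_{-4})^{-1}r^{-5}\,\d z\d r$. By Plancherel's theorem in $z$,
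\begin{equation}\label{frame}
\int r^{1-a}|\langle e_B,u\rangle|^2\,\d\mu=\frac{m_{-3-a}}{m_{-4}}\int|\xi|^a|\hat u(\xi)|^2\,\d\xi,\qquad a\in\{-2,0,1,2\}.
\end{equation}
By scaling and Euclidean invariance, for $x\ne y$,
\begin{equation}\label{balls}
\int\one_B(x)\one_B(y)\,\d\mu=\frac{C_1}{|x-y|},\qquad
\int\frac{\one_B(x)\one_B(y)}{|B|}\,\d\mu=\frac{C_2}{|x-y|^4},
\end{equation}
with finite $C_1,C_2>0$. In the same way,
\begin{equation}\label{Coulomb}
\int f_B(x)f_B(y)\,\d\mu=\frac{m_{-1}}{3m_{-4}}\,\frac1{|x-y|}.
\end{equation}
This integral converges absolutely by \eqref{balls}, and the constant is read off from \eqref{frame} with $a=-2$.

The function $\omega$ satisfies $\omega(0)=\omega'(0)=0$, $0\le\omega''\le1/2$ and $g\wedge g^2\le8\omega(g)$. Write $\rho(B)=\int_B\rho$. By Jensen's inequality on each ball and \eqref{def:cF}, for $a>0$,
\begin{equation}\label{Jensen}
\int\omega\big(a\rho(B)\big)\d\mu\le\int_{\R^3}\!\int_0^\infty\!\omega\Big(\frac{4\pi}3ar^3\rho(x)\Big)\frac{\d r\d x}{2\pi^2m_{-4}r^5}
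=\frac{c_F}{m_{-4}}\Big(\frac a3\Big)^{4/3}I(\rho).
\end{equation}

\section{Energy of the nuclei}\label{sec:nuc}

\subsection{Upper bound}

\begin{lemma}\label{lem:nuclei}
Let $\rho_0\ge0$ be a non-zero continuous function of compact support and let $\eps>0$. There is $C$ such that for every real $n\ge C$ and every density $\rho\ge n\rho_0$ there is a random finite set $R$, with intensity at most $C\rho$, for which
$$
\EE J(\rho,R)\le-(1-\eps)c_Jn^{4/3}I(\rho_0).
$$
\end{lemma}
\begin{proof}
By Vitali's covering theorem and continuity, there are finitely many disjoint closed balls $B_i$ and numbers $s,t_i>0$ such that $\rho_0\ge t_i$ on the $s$-neighbourhood of $B_i$ and $\sum t_i^{4/3}|B_i|>(1-\eps)I(\rho_0)$. Let $n_i=\lfloor nt_i|B_i|\rfloor$ and $\rho_i=n_i|B_i|^{-1}\one_{B_i}$.

In $B_i$ we place $n_i$ points that minimize $J(\rho_i,\cdot)$. We rotate them about the centre uniformly at random, independently for different $i$. Next, we translate all points and all $\rho_i$ by one vector $v$, uniformly distributed in $B(0,s)$. Finally, we add a Poisson set with intensity $\rho-\sum\rho_i(\cdot-v)\ge0$.

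Given $v$, the mean charge distribution in each ball is radial and neutral. By Newton's theorem, different balls have zero mean interaction. By \eqref{Poisson} and scaling,
$$
\EE J(\rho,R)=\sum_i(n_i/|B_i|)^{1/3}E_{n_i},
$$
and the bound follows from \eqref{def:cJ}. The points coming from $B_i$ have intensity at most $n_i/|B(0,s)|$, carried by the $s$-neighbourhood of $B_i$. This is at most $Cn\rho_0\le C\rho$.
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{prop:J}
For every $\eps>0$ there is $C$ such that for every density $\rho$ and every finite set $R$,
$$
J(\rho,R)\ge-(1+\eps)c_JI(\rho)-C\E(\sqrt\rho).
$$
\end{proposition}

We need two lemmas. The first removes the neutrality constraint from \eqref{def:cJ}.

\begin{lemma}\label{lem:jel}
Let $B$ be the unit ball. For every $\delta>0$ there is $C$ such that for all $t\ge0$ and all finite $R\subset B$,
$$
J(t\one_B,R)\ge-(1+\delta)c_J|B|t^{4/3}-C.
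$$
\end{lemma}
\begin{proof}
Let $Q=M-t|B|$. We spread each point charge over a sphere of radius $a=(1+t)^{-1/3}$. A distribution of total charge $Q$ in a ball of radius $2$ has energy at least $Q^2/4$. Hence, by Newton's theorem,
$$
J(t\one_B,R)\ge\frac{Q^2}4-M\Big(\frac1{2a}+\frac{2\pi}3a^2t\Big)\ge\frac{Q^2}8-C(1+t)^{4/3}.
$$
We may thus assume that $t$ is large and $|Q|\le Ct^{2/3}$. Then $n=\lceil t|B|+t^{3/4}\rceil\ge M$. Let $B'$ be the concentric ball with $t|B'|=n$, and let $\varsigma$ be the uniform probability measure on $B'\setminus B$. The potential of $\varsigma$ equals a constant $U$ on $B$ and is at most $U$ everywhere, so $2D(\varsigma)\le U$. If $R'$ consists of $n-M$ independent points with law $\varsigma$, then
$$
t^{1/3}E_n\le\EE J(t\one_{B'},R\cup R')=J(t\one_B,R)-Q^2U+(Q^2-n+M)D(\varsigma)\le J(t\one_B,R).
$$
Since $n/(t|B|)\to1$ as $t\to\infty$, it remains to use \eqref{def:cJ}.
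\end{proof}

In the rest of this section $u=\sqrt\rho$ and $G=I(\rho)+\E(u)$. For $M\ge2$ we let $D_k=\frac12\min_{l\ne k}|R_k-R_l|$ and $W=\sum_kD_k^{-1}$.

\begin{lemma}\label{lem:apriori}
There is an absolute constant $C$ such that for $M\ge2$ and $\delta\in(0,1]$,
\begin{gather}
\sum_k\int_{B(R_k,\delta D_k)}\frac{\rho(x)\,\d x}{|x-R_k|}\le C\E(u)+C\delta^2W^{1/4}I(\rho)^{3/4},\label{near}\\
J(\rho,R)\ge W/16-CG.\label{crude}
\end{gather}
\end{lemma}
\begin{proof}
The balls $B_k=B(R_k,D_k)$ are disjoint. We use $u^2\le2|u-\bar u|^2+2\bar u^2$ and \eqref{local} on $B_k$. This bounds the $k$-th term in \eqref{near} by $C\E_{B_k}(u)+C\delta^2\rho(B_k)/D_k$. Since $\rho(B_k)/D_k\le CD_k^{-1/4}\|\rho\|_{L^{4/3}(B_k)}$, H\"older's inequality gives \eqref{near}.

The electrostatic inequality of Lieb and Yau \cite[Lemma~1]{LY}, see also \cite[Chapter~5]{LS}, states that
$$
J(\rho,R)\ge\frac W8-\int\frac{\rho(x)\,\d x}{{\rm dist}(x,R)}.
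$$
On $\bigcup B_k$ we estimate the integral by \eqref{near} with $\delta=1$. On the complement $\int{\rm dist}(x,R)^{-4}\d x\le4\pi W$, so this part is at most $CW^{1/4}I(\rho)^{3/4}$. Young's inequality yields \eqref{crude}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:J}]
Let $\delta\in(0,1/10)$ and $A\ge\delta^{-6}$. In this proof the constants $C$ are absolute, and $C_\delta$ depend only on $\delta$.

If $M\le1$, the claim follows from Kato's inequality. If $\int\rho\le A$, then $I(\rho)\le CA^{1/3}\E(u)$ by \eqref{kin} with $\gamma=|u\rangle\langle u|$, and the claim follows from \eqref{crude}. We therefore assume that $M\ge2$, $\int\rho>A$ and $J(\rho,R)\le0$. In particular, $W\le CG$.

\emph{Step 1. Smearing.} Let
$$
\ell(x)=\delta^2\inf\{r>0:\rho(B(x,r))\ge A\}.
$$
This function is positive, finite and Lipschitz with constant $\delta^2$. By the Hardy--Littlewood maximal theorem in $L^{4/3}$,
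\begin{equation}\label{ell}
\int\ell^{-4}\le C\delta^{-8}A^{-4/3}I(\rho)\le CI(\rho).
\end{equation}
Put $a_k=\delta\,(D_k\wedge\ell(R_k))$. If $\ell(R_k)\le D_k$, then $\ell(R_k)^{-1}\le C\int_{B(R_k,D_k)}\ell^{-4}$. Hence $\sum a_k^{-1}\le C\delta^{-1}G$.

Let $\nu_k$ be the uniform probability measure on the sphere $\partial B(R_k,a_k)$, and let $w_k(x)=(|x-R_k|^{-1}-a_k^{-1})_+$. By Newton's theorem, for numbers $c_k$ and a background $\sigma$,
\begin{multline}\label{Newton}
D\Big(\sum_kc_k\nu_k-\sigma\Big)-\sum_k\frac{c_k^2}{2a_k}\\
=\Big[\sum_{k<l}\frac{c_kc_l}{|R_k-R_l|}-\sum_kc_k\int\frac{\sigma(x)\,\d x}{|x-R_k|}+D(\sigma)\Big]+\sum_kc_k\int w_k\sigma.
\end{multline}
Let $F\in L^2$ be the gradient field with $\dv F=\sum\nu_k-\rho$, so that $D(\sum\nu_k-\rho)=2\pi\int|F|^2$. From \eqref{Newton} with $c_k=1$ and $\sigma=\rho$, and from \eqref{near},
\begin{equation}\label{field}
2\pi\int|F|^2-\sum_k\frac1{2a_k}\le J(\rho,R)+C\E(u)+C\delta^2G.
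\end{equation}
For a set $B$ we let
$$
X(B)=2\pi\int_B|F|^2+\sum_{R_k\in B}\frac1{2a_k}.
$$
By \eqref{field}, $X(\R^3)\le C\delta^{-1}G$.

\emph{Step 2. Cutoff functions.} On each of the disjoint balls $B(R_k,2a_k)$ let
$$
\Theta(x)=R_k+2(|x-R_k|-a_k)_+\frac{x-R_k}{|x-R_k|},
$$
and let $\Theta(x)=x$ elsewhere. The map $\Theta$ has Lipschitz constant $2$. Let $\chi$ be radial and nonincreasing, with $\chi=1$ for $|x|\le1-5\delta$, $\chi=0$ for $|x|\ge1-4\delta$, and $|\nabla\chi|\le1/\delta$. We define
$$
B_y=B(y,\ell(y)),\qquad\chi_y(x)=\chi\big((\Theta(x)-y)/\ell(y)\big).
$$
The function $\chi_y$ is constant on the closure of each $B(R_k,a_k)$. If $x\in B(R_k,2a_k)$ and $\chi_y(x)\ne0$, then $\ell(R_k)\le2\ell(y)$, so $|\Theta(x)-x|\le a_k\le2\delta\ell(y)$. Thus $\chi_y$ vanishes outside $B(y,(1-2\delta)\ell(y))$.

If $x\in B_y$, then $|\ell(x)/\ell(y)-1|\le\delta^2$. Since $\chi$ is radially monotone, it follows that for every $x$,
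\begin{equation}\label{partition}
\int\one_{B_y}(x)\frac{\d y}{|B_y|}\le1+C\delta^2,\qquad
\Big|\int\chi_y(x)^2\frac{\d y}{|B_y|}-c_\chi\Big|\le C\delta^2,
\end{equation}
where $c_\chi\ge(1-5\delta)^3$ is the mean of $\chi^2$ on the unit ball.

\emph{Step 3. A local bound.} We claim that for every $y$, with $B=B_y$ and $c_k=\chi_y(R_k)$,
\begin{multline}\label{claim}
2\pi\int\chi_y^2|F|^2-\sum_k\frac{c_k^2}{2a_k}\\
\ge-(1+\delta)c_J\int_B\rho^{4/3}-\delta^2X(B)-C_\delta\big(\ell(y)^{-1}+A\,\E_B(u)\big).
\end{multline}
All terms scale in the same way under dilations that preserve charge, so we may assume that $B$ is the unit ball.

Let $g=\nabla\chi_y\cdot F$, and let $b(x)$ be the mean of $g$ on $B(x,s)$, where $s\le\delta$ will depend only on $\delta$. Then $b$ is supported in $B$, and
$$
\|b\|_\infty\le C_\delta X(B)^{1/2},\qquad D(b-g)\le Cs^2\|g\|_2^2\le Cs^2\delta^{-2}X(B).
$$
Let $t=\bar u^2$, where $\bar u$ is the mean of $u$ on $B$, and let $\sigma=t\chi_y-b$. We have
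$$
\sum_kc_k\nu_k-\sigma=\dv(\chi_yF)+(b-g)+\chi_y(\rho-t).
$$
Since $\rho(B)\le A$, H\"older's inequality and \eqref{local} give
$$
D(\chi_y(\rho-t))\le C\|u-\bar u\|_{L^3(B)}^2\|u+\bar u\|^2_{L^2(B)}\le CA\,\E_B(u).
$$
By the triangle inequality for $D^{1/2}$, for $s$ small enough,
\begin{equation}\label{step3a}
D\Big(\sum_kc_k\nu_k-\sigma\Big)\le2\pi\int\chi_y^2|F|^2+\frac{\delta^2}2X(B)+C_\delta A\,\E_B(u).
\end{equation}

We now estimate the right side of \eqref{Newton}. Put $t'=t+\|b\|_\infty$. Keep each $R_k$ independently with probability $c_k$, and add a Poisson set with intensity $t'\one_B-\sigma\ge0$. The resulting set $R'$ lies in $B$. By \eqref{Poisson}, the square bracket in \eqref{Newton} equals $\EE J(t'\one_B,R')$. By Lemma~\ref{lem:jel} with $\delta/2$, it is at least
$$
-(1+\delta)c_J|B|t^{4/3}-C_\delta X(B)^{2/3}-C_\delta,
$$
and $|B|t^{4/3}\le\int_B\rho^{4/3}$ by Jensen's inequality.

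The balls $B(R_k,a_k)$ with $R_k\in B$ are disjoint and lie in $2B$. Summing over these $k$, we get $\sum a_k^2\le(\sum a_k^3)^{3/4}(\sum a_k^{-1})^{1/4}\le CX(B)^{1/4}$. Therefore
$$
\sum_kc_k\int w_k\sigma\ge-C\|b\|_\infty X(B)^{1/4}\ge-C_\delta X(B)^{3/4}.
$$
By Young's inequality, the terms with $X(B)^{2/3}$ and $X(B)^{3/4}$ cost at most $\frac12\delta^2X(B)+C_\delta$. Together with \eqref{Newton} and \eqref{step3a} this proves \eqref{claim}.

\emph{Step 4. Integration.} We integrate \eqref{claim} against $\d y/|B_y|$ and divide by $c_\chi$. By \eqref{partition}, \eqref{field}, \eqref{ell} and the bound on $X(\R^3)$,
$$
J(\rho,R)\ge-(1+C\delta)c_JI(\rho)-C_\delta A^{-4/3}I(\rho)-C_\delta A\,\E(u).
$$
We choose first $\delta$ small and then $A$ large.
\end{proof}

\section{Energy of the electrons}\label{sec:el}

\subsection{One density fluctuation}

We fix a ball $B$ and write $f=f_B$. Let $P$ and $P_1$ be the projections in $L^2(\R^3)$ onto $\one_B$ and $e_B$, respectively, and let $P_+=\one_B-P$. They act trivially on spin. Since $\int f=0$ and $\int f^2=|B|$,
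$$
PfP=0,\qquad Pf^2P=P,\qquad fPf=P_1\le P_+,\qquad\|f\|_\infty\ge1.
$$
For a one-body operator $a$ we write $\d\Gamma(a)=\sum_{j=1}^Na_j$, and we put
$$
n=\d\Gamma(\one_B),\qquad n_1=\d\Gamma(P_1),\qquad n_+=\d\Gamma(P_+),\qquad S=\d\Gamma(f).
$$

\begin{lemma}\label{lem:mode}
For $\lambda>0$, $b\in\R$ and $\delta\in(0,1]$,
$$
n_1+\frac\lambda2\big[(S-b)^2-\d\Gamma(f^2)\big]\ge-(1+\delta)\,\omega(\lambda n)\one_{\{n\ge2\}}-\frac{3\lambda}{\delta}\|f\|_\infty^2\,n_+.
$$
\end{lemma}
\begin{proof}
We work on the full tensor product. Let $A=\d\Gamma(Pf)$. All our operators commute with each $\one_B(x_j)$. We may thus fix the set of particles that lie in $B$ and treat $n$ as a number. The case $n=0$ is trivial.

Let $s\in(0,1]$ and $Y=A-A^*$. We have $[S,Y]=\d\Gamma(2P_1-f^2P-Pf^2)$. Expanding $(S-b+sY)^*(S-b+sY)\ge0$, we obtain
\begin{equation}\label{uncert}
(S-b)^2-\d\Gamma(f^2)\ge\d\Gamma\big(s^2P-(\one_B-sP)f^2(\one_B-sP)-2sP_1\big)-s^2Y^*Y.
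\end{equation}
If $n=1$, we take $s=1$. Then $Y^*Y=\d\Gamma(P+P_1)$, so the right side is at least $-4\|f\|_\infty^2n_+$, which suffices.

Let $n\ge2$. Since $\one_B-sP=(1-s)P+P_+$,
$$
(\one_B-sP)f^2(\one_B-sP)\le(1+\delta)(1-s)^2P+(1+\delta^{-1})\|f\|_\infty^2P_+.
$$
Hence the first term on the right of \eqref{uncert} is at least
$$
\big(s^2-(1+\delta)(1-s)^2\big)n-5\delta^{-1}\|f\|_\infty^2n_+.
$$
The sum defining $A$ has $n$ non-zero terms, so $A^*A\le nn_1$ by the Cauchy--Schwarz inequality. Also $AA^*=A^*A+\d\Gamma(P-P_1)\le nn_1+n$. For $s<1$ we get
$$
Y^*Y\le\frac2{1-s}A^*A+\frac2{1+s}AA^*\le\frac{4nn_1}{1-s^2}+\frac{2n}{1+s}.
$$
We insert these bounds in \eqref{uncert} and use $(1-s)^2\le\frac{1-s}{1+s}$. This gives
$$
(S-b)^2-\d\Gamma(f^2)\ge-(1+\delta)\frac{1-s}{1+s}\,n-\frac{4s^2}{1-s^2}\,nn_1-\frac5\delta\|f\|_\infty^2n_+.
$$
Finally, let $s=(1+2\lambda n)^{-1/2}$. Then $\frac{\lambda n}2\cdot\frac{4s^2}{1-s^2}=1$ and $\frac{\lambda n}2\cdot\frac{1-s}{1+s}=\omega(\lambda n)$.
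\end{proof}

\subsection{Lower bound}\label{sec:lower}

In this subsection we fix $\delta\in(0,1]$ and take $\psi$ from Lemma~\ref{lem:psi}. The constants $C$ depend only on $\delta$ and $\psi$. For a state $\Psi$ we let $h(B)=\langle e_B,\gamma e_B\rangle$. Then $h(B)=\langle n_1\rangle\le\rho(B)$, and $\int h\,\d\mu=T$ by \eqref{frame}.

\begin{lemma}\label{lem:low}
Let $\theta>0$ and let $\cS$ be a measurable set of balls on which $h\le\theta q$. Then
$$
\int_{\cS^c}h\,\d\mu\ge(1+\delta)^{-2}Kq^{-1/3}I(\rho)-C\theta^{1/3}T.
$$
\end{lemma}
\begin{proof}
We define an operator $L$ on $L^2(\R^3)$ by
$$
\langle v,Lu\rangle=\int_{\cS^c}\langle v,|p|^{-1}e_B\rangle\langle e_B,u\rangle\,\d\mu.
$$
The Cauchy--Schwarz inequality with weights $r^{-1}$ and $r$, together with \eqref{frame} for $a=2$ and $a=0$, gives
$$
\|L\|^2\le m_{-5}m_{-3}/m_{-4}^2\le1+\delta.
$$
The same inequality without weights, together with \eqref{frame} for $a=1$, gives $\E(Lu)\le\int_{\cS^c}|\langle e_B,u\rangle|^2\d\mu$. Let $\rho_L$ be the density of $L\gamma L^*$. By \eqref{kin},
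\begin{equation}\label{lowpart}
\int_{\cS^c}h\,\d\mu\ge\Tr|p|L\gamma L^*\ge(1+\delta)^{-1}Kq^{-1/3}I(\rho_L).
\end{equation}

By \eqref{frame}, the operator $1-L$ is given by the same integral taken over $\cS$. We have $|p|^{-1}e_B(x)=r^{-1/2}\tilde\psi((x-z)/r)$, where $\tilde\psi=(2\pi^2)^{-1}|x|^{-2}*\psi$. This function is bounded and $O(|x|^{-4})$ at infinity, hence integrable. Put
$$
\tilde h(x,r)=\int r^{-3}\Big|\tilde\psi\Big(\frac{x-z}r\Big)\Big|\,(h\one_\cS)(B(z,r))\,\d z,\qquad
t(x)=\int_0^\infty\tilde h(x,r)\frac{\d r}{r^5}.
$$
Then $\tilde h\le C\theta q$ and $\int t\le CT$.

Let $\rho'$ be the density of $(1-L)\gamma(1-L)^*$. We write $\gamma=\sum|u_i\rangle\langle u_i|$, apply Minkowski's inequality in $\ell^2$, and then the Cauchy--Schwarz inequality in $z$ and in $r$. For almost every $x$ and every $r_0>0$,
$$
\sqrt{\rho'(x)}\le C\int_0^\infty r^{-5/2}\,\tilde h(x,r)^{1/2}\,\d r\le C\sqrt{r_0t(x)}+C\sqrt{\theta q}\;r_0^{-3/2}.
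$$
Optimizing in $r_0$ gives $\rho'^{\,4/3}\le C(\theta q)^{1/3}t$. Since $\sqrt\rho\le\sqrt{\rho_L}+\sqrt{\rho'}$,
$$
I(\rho)\le(1+\delta)I(\rho_L)+C(\theta q)^{1/3}T.
$$
We combine this with \eqref{lowpart}.
\end{proof}

\begin{proposition}\label{prop:el}
For every $\delta\in(0,1]$ there is $\alpha_1>0$ such that for all $\alpha\le\alpha_1$, all $q,N\in\NN$ and all states $\Psi$,
$$
(1+\delta)T+\alpha\Ei\ge\Big[(1+\delta)^{-2}Kq^{-1/3}-(1+\delta)^3c_F\alpha^{4/3}\Big]I(\rho).
$$
\end{proposition}
\begin{proof}
By \eqref{kin} we may assume that $\Ei\le0$. Fix $\theta$ so that the last term in Lemma~\ref{lem:low} costs at most $\delta T/2$, and let $\cS=\{B:\rho(B)\le\theta q\}$. Put $\lambda=3\alpha m_{-4}/m_{-1}$. For each ball let $b=\int f_B\rho=\langle S\rangle$. By \eqref{Coulomb} and Fubini's theorem,
$$
\alpha\Ei=\frac\lambda2\int\big\langle(S-b)^2-\d\Gamma(f_B^2)\big\rangle\,\d\mu.
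$$

On $\cS^c$ we drop the square. The integrand is then at least $-C\rho(B)$, and by \eqref{Jensen} and \eqref{kin},
$$
\int_{\cS^c}\rho(B)\,\d\mu\le8\theta q\int\omega\Big(\frac{\rho(B)}{\theta q}\Big)\d\mu\le Cq^{-1/3}I(\rho)\le CT.
$$
On $\cS$ we use Lemma~\ref{lem:mode}. We have $\langle u,P_+u\rangle=(2|B|)^{-1}\iint_{B\times B}|u(x)-u(y)|^2\d x\d y$, so $\int\langle n_+\rangle\d\mu=CT$ by \eqref{balls}. Altogether,
\begin{equation}\label{el1}
T+\alpha\Ei\ge\int_{\cS^c}h\,\d\mu-(1+\delta)\int\big\langle\omega(\lambda n)\one_{\{n\ge2\}}\big\rangle\,\d\mu-C\alpha T.
\end{equation}

It remains to replace $n$ by its mean $\rho(B)$. Let $\zeta(B)=\langle n(n-1)\rangle-\rho(B)^2$. Then
\begin{equation}\label{el2}
\big\langle\omega(\lambda n)\one_{\{n\ge2\}}\big\rangle\le\omega(\lambda\rho(B))+\frac{\lambda^2}2\big(\zeta(B)+\rho(B)\wedge\rho(B)^2\big).
\end{equation}
For $\rho(B)\le1$ this holds because $\omega(\lambda n)\one_{\{n\ge2\}}\le\frac12\lambda^2n(n-1)$. For $\rho(B)>1$ it follows from Taylor's formula, because the variance of $n$ is $\zeta(B)+\rho(B)$.

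By \eqref{balls}, $\int\zeta\,\d\mu=2C_1\Ei\le0$. By \eqref{Jensen} and Lemma~\ref{lem:psi}, the integral of the right side of \eqref{el2} is therefore at most
$$
\big(m_{-4}/m_{-1}^4\big)^{1/3}c_F\alpha^{4/3}I(\rho)+C\alpha^2I(\rho)\le(1+\delta)^2c_F\alpha^{4/3}I(\rho),
$$
if $\alpha$ is small. We also require that $C\alpha\le\delta/2$ in \eqref{el1}, and we apply Lemma~\ref{lem:low}.
\end{proof}

\subsection{Upper bound}\label{sec:upper}

Let $u_1,\dots,u_r\in C_c^\infty(\R^3)$ be real and orthonormal. In this subsection $r$ denotes their number. We put
$$
\mathfrak h=\textstyle\bigwedge^rL^2(\R^3),\quad\Phi=u_1\wedge\dots\wedge u_r,\quad\rho_0=\sum_iu_i^2,\quad T_0=\sum_i\E(u_i),
$$
where $\|\Phi\|=1$, and we let $\cT=\sum_{j=1}^r|p_j|$ on $\mathfrak h$.

Let $\mathcal F$ be the symmetric Fock space over $\mathfrak h$, with number operator $\cN$. A vector in the sector $\cN=m$ is a function of $mr$ points of $\R^3$. Hence $H$, $T$, $\rho$ and $\Ei$ make sense on $\mathcal F$, and \eqref{split} remains true.

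If $m\le q$, we can give the variables of the $i$-th factor $\mathfrak h$ the $i$-th spin state and then antisymmetrize. After normalization this embeds the sector $\cN=m$ isometrically in $\bigwedge^{mr}L^2(\R^3;\mathbb C^q)$ and preserves $\langle H\rangle$. Thus
\begin{equation}\label{embed}
(q,\alpha,Z)\text{ is stable}\quad\Longrightarrow\quad H\ge0\text{ on the sectors }\cN\le q.
\end{equation}

\begin{proposition}\label{prop:trial}
Let $\eps\in(0,1/10)$. There is $C=C(\eps,u_1,\dots,u_r)$ such that for all $\alpha\le1$ and all real $n\ge C/\alpha$ there is a state in $\mathcal F$ with density $\rho\ge n\rho_0$ for which
\begin{gather*}
T+\alpha\Ei\le nT_0-(1-7\eps)c_F(\alpha n)^{4/3}I(\rho_0)+C\alpha T,\\
T\le Cn+C(\alpha n)^{4/3},\qquad\langle\cN\rangle\le n+C\alpha n,\qquad\langle\cN^2\rangle-\langle\cN\rangle^2\le Cn.
\end{gather*}
\end{proposition}
\begin{proof}
\emph{Step 1. The modes.} Choose finitely many disjoint cubes $Q$ such that the numbers $t_Q=\sup_Q\rho_0>0$ satisfy $\inf_Q\rho_0\ge(1-\eps)t_Q$ and $\sum|Q|t_Q^{4/3}\ge(1-\eps)I(\rho_0)$.

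Consider the normalized products of sines that are the Dirichlet eigenfunctions of these cubes, extended by zero. Let $\varphi_k$ run through those whose eigenvalue $\tau_k^2$ satisfies $\eta\le(\alpha n)^{-1/3}\tau_k\le1/\eta$, where $\eta>0$ is small and fixed. There are at most $C\alpha n$ of them. If $\varphi_k$ belongs to the cube $Q$, we put $f_k=t_Q^{-1/2}\varphi_k$ and
$$
g_k=\frac{4\pi\alpha nt_Q}{\tau_k^3},\qquad\sigma_k=1-\frac1{\sqrt{1+2g_k}},\qquad
F_k=\Big(\sum_{j=1}^rf_k(x_j)-\int f_k\rho_0\Big)\Phi\in\mathfrak h.
$$
The $f_k$ are uniformly bounded, and the $\sigma_k$ are bounded away from $1$.

For real $f$, the variance of $\sum f(x_j)$ in the state $\Phi$ is $\int f^2\rho_0-\sum_{i,j}\langle u_i,fu_j\rangle^2$. This shows that $\|\sum c_kF_k\|^2\le\sum c_k^2$ for real $c_k$. Using also the Riemann--Lebesgue lemma, we get
\begin{equation}\label{Bessel}
\sum_k|F_k\rangle\langle F_k|\le1,\qquad\|F_k\|^2\ge1-\eps-o(1).
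\end{equation}
Here and below $o(1)\to0$ uniformly in $k$ as $\alpha n\to\infty$.

We have $\sum_i\E(f_ku_i)\le\sum_i\|f_ku_i\|_2\|\nabla(f_ku_i)\|_2\le\tau_k+C$. Since $f_k(x_i)$ commutes with $|p_j|$ for $i\ne j$, the triangle inequality gives
\begin{equation}\label{kinF}
\langle F_k,\cT F_k\rangle\le(\sqrt{\tau_k}+C)^2=(1+o(1))\tau_k.
\end{equation}
Let $\varrho_k(x_1)=r\int\Phi F_k\,\d x_2\cdots\d x_r$. Then $\int\varrho_kf_k=\|F_k\|^2$, and by the Cauchy--Schwarz inequality in Fourier space,
\begin{equation}\label{gain}
\alpha nD(\varrho_k)\ge\frac{2\pi\alpha n\|F_k\|^4}{\|\nabla f_k\|_2^2}\ge\frac12\big(1-2\eps-o(1)\big)\tau_kg_k.
\end{equation}

\emph{Step 2. The state.} We define real finite rank operators on $\mathfrak h$ by
$$
\Sigma=\sum_k\sigma_k|F_k\rangle\langle F_k|,\qquad\Gamma=\frac{\Sigma^2}{4(1-\Sigma)},\qquad\Pi=-\sqrt{\Gamma(1+\Gamma)}.
$$
Then $\Gamma+\Pi=-\Sigma/2$, and $\Gamma\le C$ by \eqref{Bessel}. The function $x^2/(1-x)$ is operator convex on $[0,1)$ and vanishes at $0$. By \eqref{Bessel} and the operator Jensen inequality for contractions \cite{HP},
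\begin{equation}\label{opJ}
\Gamma\le\sum_k\frac{\sigma_k^2}{4(1-\sigma_k)}|F_k\rangle\langle F_k|.
\end{equation}

As in \cite{Sol}, we take the squeezed vacuum with one-body density matrix $\Gamma$ and pair kernel $\Pi$, and we displace it by $\sqrt n\,\Phi$. The resulting state has one-body density matrix $n|\Phi\rangle\langle\Phi|+\Gamma$ on $\mathfrak h$. In particular, $\rho\ge n\rho_0$ and $T=nT_0+\Tr\cT\Gamma$. By Wick's theorem, its two-body density at $X,Y\in\R^{3r}$ is
\begin{multline}\label{Wick}
\big(n\Phi(X)^2+\Gamma(X,X)\big)\big(n\Phi(Y)^2+\Gamma(Y,Y)\big)\\
-n\Phi(X)\Sigma(X,Y)\Phi(Y)+\Gamma(X,Y)^2+\Pi(X,Y)^2.
\end{multline}
The bounds on $T$, on $\langle\cN\rangle$ and on the variance of $\cN$ follow from \eqref{kinF}, \eqref{opJ} and \eqref{Wick}.

\emph{Step 3. The energy.} By Kato's inequality, the repulsion between variables of the same factor $\mathfrak h$ is at most $CT$. To get the repulsion between different factors, we integrate \eqref{Wick} against $\frac12\sum_{i,j}|x_i-y_j|^{-1}$. The first term gives $D(\rho)$, and the second gives $-n\sum\sigma_kD(\varrho_k)$. By Kato's inequality in $X$ for fixed $Y$, the last two terms give at most $C\Tr\cT(\Gamma^2+\Pi^2)\le CT$. Hence
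$$
T+\alpha\Ei\le nT_0+\sum_k\Big[\frac{\sigma_k^2}{4(1-\sigma_k)}\langle F_k,\cT F_k\rangle-\alpha n\sigma_kD(\varrho_k)\Big]+C\alpha T.
$$
By the choice of $\sigma_k$,
$$
\frac{\sigma_k^2}{4(1-\sigma_k)}-\frac{g_k\sigma_k}2=-\omega(g_k),\qquad\frac{g_k\sigma_k}2\le2\omega(g_k).
$$
In view of \eqref{kinF} and \eqref{gain}, the $k$-th bracket is at most $-(1-5\eps)\tau_k\omega(g_k)$ for large $\alpha n$. The sum of $\tau_k\omega(g_k)$ over one cube $Q$ is, after rescaling, a Riemann sum for the integral \eqref{def:cF} over a spherical shell. If $\eta$ is small and $\alpha n$ is large, it is at least $(1-\eps)c_F|Q|(\alpha nt_Q)^{4/3}$. It remains to sum over $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:MAIN}}\label{sec:proof}

\begin{proof}[Proof of stability]
We apply Proposition~\ref{prop:el} with $(1+2\delta)\alpha$ in place of $\alpha$ and divide by $1+2\delta$. For small $\alpha$,
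$$
\frac{1+\delta}{1+2\delta}\,T+\alpha\Ei\ge\Big[(1+2\delta)^{-3}Kq^{-1/3}-(1+2\delta)^4c_F\alpha^{4/3}\Big]I(\rho).
$$
By Proposition~\ref{prop:J} and \eqref{kin},
$$
\alpha Z^2J(\rho/Z,R)\ge-(1+\delta)c_J\,\alpha Z^{2/3}I(\rho)-C_\delta Z\alpha\,T.
$$
If $C_\delta Z\alpha\le\delta/(1+2\delta)$, then \eqref{split} gives
$$
\langle H\rangle\ge\Big[(1+2\delta)^{-3}Kq^{-1/3}-(1+2\delta)^4\Lambda\Big]I(\rho).
$$
It suffices to choose $\delta$ with $(1+2\delta)^7(1-\eps)\le1$.
\end{proof}

\begin{proof}[Proof of instability]
Suppose that the assertion fails. Then there are $K'>K$ and a sequence of stable triples with $\alpha\to0$, $Z\alpha\to0$ and $q^{1/3}\Lambda\ge K'$. Note that $\Lambda\to0$. Decreasing $q$ preserves stability, so we may assume that $q^{1/3}\Lambda\to K'$. Since $\Lambda^3$ is comparable to $\alpha^3(Z^2+\alpha)$, it follows that
$$
\alpha q\to\infty,\qquad q/Z\to\infty,\qquad(\alpha q)^{4/3}\le Cq.
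$$

There is $0\le\gamma\le1$ with $\Tr|p|\gamma-K'I(\rho_\gamma)<0$. Taking the real part of its kernel and truncating, we may assume that $\gamma$ is real and of finite rank. It is then a convex combination of real projections, and by concavity the inequality holds for one of them. By approximation in $H^{1/2}$ we obtain $u_1,\dots,u_r$ as in Subsection~\ref{sec:upper} with $T_0<K'I(\rho_0)$. We fix $\eps\in(0,1/10)$ so that
$$
T_0<(1-7\eps)(1-\eps)^{1/3}K'I(\rho_0).
$$

Take the state from Proposition~\ref{prop:trial} with $n=(1-\eps)q$. It has $T\le Cq$. Take $R$ from Lemma~\ref{lem:nuclei}, applied to $\rho/Z\ge(n/Z)\rho_0$. By \eqref{split}, for some $c>0$ and far enough along the sequence,
\begin{equation}\label{neg}
\EE\langle H\rangle\le nT_0-(1-7\eps)\Lambda n^{4/3}I(\rho_0)+C\alpha q\le-cq.
\end{equation}

By \eqref{embed}, the sectors $\cN\le q$ contribute a nonnegative amount for every $R$. In the other sectors we keep only the attraction. The intensity of $R$ is at most $C\rho/Z$, so by Kato's inequality, for every $x$,
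$$
\EE\sum_k\frac Z{|x-R_k|}\le C\int\frac{\rho(y)\,\d y}{|x-y|}\le CT\le Cq.
$$
Eventually $\langle\cN\rangle\le(1-\eps/2)q$, and then $\cN\one_{\{\cN>q\}}\le Cq^{-1}(\cN-\langle\cN\rangle)^2$. Therefore
$$
\EE\langle H\rangle\ge-C\alpha q\,\langle\cN\one_{\{\cN>q\}}\rangle\ge-C\alpha q.
$$
This contradicts \eqref{neg} as $\alpha\to0$.
\end{proof}

\section{Further analysis and consequences}\label{sec:further}

\subsection{All values of the parameters}

The form $H/\alpha$ is decreasing in $\alpha$. Thus decreasing $\alpha$ preserves stability.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $\alpha_0\le1$ be given by Theorem~\ref{thm:MAIN} with $\eps=1/2$. Recall that $\Lambda^3$ is comparable to $\alpha^3(Z^2+\alpha)$.

Assume that $Z\alpha\le2/\pi$ and $q\alpha^3(Z^2+\alpha)\le c$, with $c$ small. Then $\alpha\le c^{1/4}\le\alpha_0$. If $Z\alpha\le\alpha_0$, stability follows from Theorem~\ref{thm:MAIN}. Otherwise $q\alpha\le c/\alpha_0^2\le1/47$, and we use \eqref{LY}.

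If $Z\alpha>2/\pi$, the triple is unstable because Kato's inequality is sharp. If $\alpha>3$, it is unstable by \eqref{LY}. In the remaining case let $\alpha'=\alpha_0\alpha/3$. Then $\alpha'\le\alpha_0$, $Z\alpha'\le\alpha_0$ and
$$
q\alpha'^{\,3}(Z^2+\alpha')\ge(\alpha_0/3)^4\,q\alpha^3(Z^2+\alpha).
$$
If the right side is large enough, $(q,\alpha',Z)$ is unstable by Theorem~\ref{thm:MAIN}, and so is $(q,\alpha,Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
For fixed $Z$ and $\alpha=aq^{-1/3}Z^{-2/3}$ we have $q^{1/3}\Lambda\to ac_J$. This gives the first limit.

Now let $\alpha=aq^{-1/4}$, so that $q^{1/3}\Lambda=c_Fa^{4/3}+c_Jaq^{1/12}Z^{2/3}$, and let $q$ be large. If $c_Fa^{4/3}<K$, the triple with $Z=1/q$ is stable by Theorem~\ref{thm:MAIN}. If $c_Fa^{4/3}>K$, the same theorem gives instability whenever $Z\alpha\le\alpha_0$, where $\alpha_0$ depends only on $a$. For $Z\alpha>\alpha_0$ we have $q\alpha^3Z^2\ge\alpha_0^2aq^{3/4}$, and instability follows from Theorem~\ref{thm:all}.
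\end{proof}

\subsection{Bosons}\label{sec:bosons}

Let $K_1$ be the best constant in $\|u\|_2^{2/3}\E(u)\ge K_1\int|u|^{8/3}$.

\begin{corollary}
Theorem~\ref{thm:MAIN} holds with $K_1$ in place of $K$ if stability of $(q,\alpha,Z)$ is taken to mean that $H\ge0$ on symmetric functions in $L^2(\R^{3N})$, for all $N\le q$ and all $R$.
\end{corollary}
\begin{proof}
Now $\|\gamma\|\le\Tr\gamma\le q$. By the first inequality in \eqref{kin}, every trace class $\gamma'\ge0$ satisfies $\Tr|p|\gamma'\ge K_1(\Tr\gamma')^{-1/3}I(\rho_{\gamma'})$. Since $\Tr L\gamma L^*\le(1+\delta)q$, inequality \eqref{lowpart} holds with $K_1$, and so does Proposition~\ref{prop:el}. In the proof of instability we take $r=1$ and a real $u_1$ that is nearly optimal for $K_1$. Then \eqref{embed} is the definition of stability. The rest is unchanged.
\end{proof}

\subsection{Heavy nuclei}\label{sec:heavy}

We complete the picture for $\alpha\to0$ with the simpler case in which $Z\alpha$ stays away from zero. Let $\mathcal R$ be the set of those $(\kappa,\beta)\in(0,\infty)^2$ for which the reduced Hartree--Fock energy
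\begin{equation}\label{rHF}
\Tr|p|\gamma+\kappa^2J(\rho_\gamma/\kappa,R)
\end{equation}
is nonnegative for all $R$ and all trace class $0\le\gamma\le\beta$ of finite kinetic energy.

\begin{proposition}
Suppose that $\alpha\to0$ and $(Z\alpha,q\alpha)\to(\kappa,\beta)\in(0,\infty)^2$. If $(\kappa,\beta)$ is an interior point of $\mathcal R$, the triples are eventually stable. If $(\kappa,\beta)\notin\mathcal R$, they are eventually unstable.
\end{proposition}
\begin{proof}
In the first case there is $t>1$ such that eventually $(tZ\alpha,tq\alpha)\in\mathcal R$. Testing \eqref{rHF} with $t\alpha\gamma$, we get $\alpha Z^2J(\rho/Z,R)\ge-T/t$. The Lieb--Oxford inequality $\Ei\ge-1.68\,I(\rho)$, see \cite{LO}, and \eqref{kin} now give
$$
\langle H\rangle\ge(1-1/t-C\alpha q^{1/3})T.
$$
This suffices, because $\alpha q^{1/3}\to0$.

In the second case \eqref{rHF} is negative for some $R$ and $\gamma=\beta\gamma_0$, where $0\le\gamma_0\le1$ has finite rank. We occupy each of the $q$ spin copies of each eigenfunction of $\gamma_0$ independently, with probability equal to its eigenvalue. For the resulting random Slater determinant, dropping the exchange terms gives
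$$
\alpha\,\EE\langle H\rangle\le q\alpha\Tr|p|\gamma_0+(Z\alpha)^2J(q\rho_{\gamma_0}/Z,R).
$$
The right side converges to the negative value of \eqref{rHF}.
\end{proof}

\end{document}
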